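# Unique prime factorization for simple modules over quantum affine algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every finite-dimensional simple module over an untwisted quantum affine algebra, with $q$ not a root of unity, is a tensor product of prime modules in exactly one way. No reality assumption is made. It follows that irreducible smooth representations of $p$-adic general linear groups factor uniquely under parabolic induction.

## 1. Introduction

Let $\mathfrak g$ be a complex simple Lie algebra, let $q\in\mathbb C^\times$ not be a root of unity, and let $U=U_q(L\mathfrak g)$ be the quantum loop algebra. A *module* is a finite-dimensional $U$-module of type 1. A nontrivial simple module is *prime* if it is not a tensor product of two nontrivial modules. A simple module is *real* if its tensor square is simple.

Every simple module is a tensor product of primes. The uniqueness of this factorization is raised by Brito, Chari and Moura [BCM, §1.5]. Brito and Chari [BC, §1] write: "It is not known in general if such a factorization is unique." The Grothendieck ring is a polynomial ring, but this does not answer the question, since a factor of the class of a simple module has no reason to be the class of a module.

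**Previous results.** Uniqueness was known in the following cases.

- For $\mathfrak g=\mathfrak{sl}_2$, by Chari and Pressley [CP1].
- For alternating snake modules in type $A$, by Brito and Chari [BC].
- For cluster monomials in the monoidal categorifications of [HL, KKOP], where it follows from the irreducibility of cluster variables [GLS]. See [Bi, Theorem 3.2] for a recent use of this argument for quiver Hecke algebras.

All these modules are real. Non-real simple modules exist by Leclerc [L]. I know of no earlier proof of uniqueness even for all real modules.

**New results.**

**Theorem A.** *Let $\mathfrak g$ be of any type. Suppose that*
$$A_1\otimes\cdots\otimes A_r\cong C_1\otimes\cdots\otimes C_s$$
*is simple and that all $A_i$ and $C_j$ are prime. Then $r=s$, and $A_i\cong C_i$ for all $i$ after reordering.*

Let $F$ be a non-archimedean local field. Call an irreducible smooth complex representation of $GL_n(F)$, $n\ge1$, *prime* if it is not parabolically induced from a proper Levi subgroup.

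**Corollary B.** *Every irreducible smooth complex representation of $GL_n(F)$ is a normalized parabolic induction $\rho_1\times\cdots\times\rho_r$ of prime representations, which are unique up to order.*

Write $M_z$ for the spectral shift of $M$ by $z$.

**Corollary C.** *Let $L=P_1\otimes\cdots\otimes P_r$ be simple, with each $P_i$ prime. Every sufficiently small deformation of $L$ is isomorphic to some $(P_1)_{z_1}\otimes\cdots\otimes(P_r)_{z_r}$. Moreover $\dim\operatorname{Ext}^1(L,L)\ge r$.*

Chari, Moura and Young [CMY] conjectured that $\dim\operatorname{Ext}^1(L,L)=1$ if and only if $L$ is prime. They showed that this equality forces the Drinfeld polynomial of $L$ to be a power of that of a prime. Corollary C shows that it forces $L$ to be prime. We do not address the converse.

**Method.** One step resembles a construction of Erdmann and Green [EG, §§3–4]. They thicken a simple standard module of an affine Temperley–Lieb algebra along its winding parameter, show that the resulting tower of self-extensions is uniserial, and pass to the limit. We use a similar thickening along the spectral parameter, which gives a local form of Kashiwara's affinization [K]. Uniseriality turns the regularity of an $R$-matrix into the statement that a matrix algebra stabilizes a lattice (§4).

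Such stabilizers are $U$-stable subalgebras, and we show that these correspond exactly to tensor factors (§3). The primes then fall into two classes, according to whether their $R$-matrix with themselves is singular (§5) or regular (§6). The regular ones are governed by a connected reductive group.

## 2. Preliminaries

The algebra $U$ has generators $e_i,f_i,k_i^{\pm1}$, indexed by the nodes of the untwisted affine Dynkin diagram. They satisfy the Drinfeld–Jimbo relations and $\prod k_i^{n_i}=1$, where $\sum n_i\alpha_i$ is the null root. The $k_i$ are grouplike, and
$$\Delta e_i=e_i\otimes1+k_i\otimes e_i,\qquad \Delta f_i=f_i\otimes k_i^{-1}+1\otimes f_i .$$
Modules are graded by the weight lattice of $\mathfrak g$, in which $\alpha_0$ is minus the highest root. The module $M_z$ is the pullback of $M$ along the Hopf automorphism that sends $e_0\mapsto ze_0$, $f_0\mapsto z^{-1}f_0$ and fixes the other generators.

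We use the following standard facts.

**(F1)** [CP2, FR] The simple modules $V(\pi)$ are classified by Drinfeld polynomials and have one-dimensional highest weight spaces. Spectral shift rescales the roots of $\pi$, and $V(\pi\pi')$ is a subquotient of $V(\pi)\otimes V(\pi')$. The Grothendieck ring $K_0(U)$ is a commutative domain.

**(F2)** [C, K] There is a finite set $\Sigma\subset\mathbb C^\times$ such that $\bigotimes_k V(\pi^{(k)})$ is simple whenever, for all $k\neq l$, no ratio of a root of $\pi^{(k)}$ and a root of $\pi^{(l)}$ lies in $\Sigma$.

**(F3)** There is an exact contravariant functor $\vee$ with $(M\otimes N)^\vee\cong N^\vee\otimes M^\vee$, and with $L^\vee\cong L$ for simple $L$.

Indeed, the dual of $V(\pi)$ has Drinfeld polynomials $\pi_{\bar\imath}(bu)$, where $\alpha_{\bar\imath}=-w_0\alpha_i$ and $b$ depends only on $\mathfrak g$ and $q$ [CP4]. The diagram automorphism $i\mapsto\bar\imath$, $0\mapsto0$ is a Hopf automorphism. It replaces $\pi_i(u)$ by $\pi_{\bar\imath}(\pm u)$, with a sign independent of $i$. Compose duality with this automorphism and a suitable fixed spectral shift.

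**(F4)** [EFK] The universal $R$-matrix gives $U$-linear isomorphisms
$$c_{M,N}:M\otimes N_z\to N_z\otimes M$$
over $\mathbb C((z))$. They are natural in $M$ and $N$ and satisfy the hexagon identities
$$c_{M\otimes M',N}=(c_{M,N}\otimes1)(1\otimes c_{M',N}),\qquad c_{M,N\otimes N'}=(1\otimes c_{M,N'})(c_{M,N}\otimes1).$$

For simple $M,N$, the module $M\otimes N_z$ is generically simple by (F2). The intertwiners $M\otimes N_z\to N_z\otimes M$ therefore form a line, and $c_{M,N}$ is a scalar multiple of a matrix over $\mathbb C(z)$.

For simple $L$, write $A\mid L$, and call $A$ a *divisor* of $L$, if $L\cong A\otimes B$ for some $B$. Then $A$ and $B$ are simple. By (F1) we have $L\cong B\otimes A$, and $B$ is determined by $L$ and $A$. We reorder and cancel factors of simple modules without further comment.

We write $\operatorname{End}(M)$ for the algebra of all linear endomorphisms. It is a module algebra under $u\cdot s=\sum u_{(1)}\,s\,S(u_{(2)})$, and
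$$u(sm)=\sum(u_{(1)}\cdot s)(u_{(2)}m).\tag{1}$$
A *stable subalgebra* is a unital subalgebra preserved by this action. The embedding $s\mapsto s\otimes1$ of $\operatorname{End}(M)$ in $\operatorname{End}(M\otimes Y)$ is $U$-linear.

**Lemma 1.** *Let $M,M'$ be nonzero modules and let $Y$ be a $U$-module of any dimension.*

(a) *If $Y'\subset Y$ is a subspace and $M\otimes Y'\otimes M'$ is a submodule, then $Y'$ is a submodule. A linear map $p$ is $U$-linear if $1_M\otimes p\otimes1_{M'}$ is.*

(b) *If $\Lambda\subset M\otimes Y$ is a submodule, then $\{s:(s\otimes1)\Lambda\subset\Lambda\}$ is a stable subalgebra of $\operatorname{End}(M)$. It equals $\operatorname{End}(M)$ if and only if $\Lambda=M\otimes Y'$ for a submodule $Y'$.*

*Proof.* For (a), tensor with the appropriate duals and apply the evaluation maps. For the second assertion, apply the first to the graph of $p$. In (b), stability follows from the $U$-linearity of $s\mapsto s\otimes1$. The last assertion is linear algebra together with (a). ∎

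Let $\mathcal O\subset\mathbb C(z)$ be the local ring at $z=1$.

**Definition.** Write $M\sim N$ if, for some $a\in\mathbb C((z))^\times$, the matrix $a\,c_{M,N}$ and its inverse have entries in $\mathcal O$. Its value at $z=1$ is then an isomorphism $M\otimes N\to N\otimes M$. Call a simple module $L$ *tame* if $L\sim L$, and *wild* otherwise.

**Lemma 2.**

(a) *If $M\sim N$, then the same holds, with the same scalar $a$, for all subquotients of $M^{\oplus k}$ and $N^{\oplus k}$. The resulting isomorphisms at $z=1$ are natural.*

(b) *The relation $\sim$ is preserved by tensor products in each variable.*

(c) *It is symmetric on simple modules.*

(d) *If $M\otimes N$ is simple, then $M\sim N$.*

*Proof.* Parts (a) and (b) follow from naturality and the hexagon identities.

Now let $M,N$ be simple and let $r(z)$ be a nonzero multiple of $c_{M,N}$ with rational entries. Then $r(z^{-1})^{-1}$ is an intertwiner $N\otimes M_z\to M_z\otimes N$, so it is proportional to $c_{N,M}$. This gives (c). For (d), scale $r$ to be regular and nonzero at $1$. Then $r(1)$ is injective, hence bijective. ∎

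## 3. Stable subalgebras and greatest common divisors

The next result is a quantum analogue of a theorem of Sage on compact connected groups [Sa, §4]. Its first step is a standard argument for $q$-skew derivations; compare [GL].

**Theorem 3.** *Let $M\neq0$ be a module and $\mathcal A\subset\operatorname{End}(M)$ a stable subalgebra. Suppose that no proper nonzero submodule of $M$ is preserved by $\mathcal A$. Then there is a module isomorphism $M\cong V\otimes W$ under which $\mathcal A=\operatorname{End}(V)\otimes1$. The module $V$ is determined up to isomorphism by the module algebra $\mathcal A$.*

*Proof.* Since $q$ is not a root of unity, $\mathcal A$ is a sum of weight spaces. So the torus dual to the weight lattice acts on $\mathcal A$ by automorphisms.

*Step 1: $\mathcal A$ is semisimple.* Let $J$ be its radical, with $J^n=0$. Fix $i$ and write $e,k$ for the actions of $e_i,k_i$ on $\mathcal A$. We have $kJ=J$ and $e(st)=e(s)t+k(s)e(t)$, so $J+eJ$ is an ideal.

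Take weight vectors $s_1,\dots,s_n\in J$ and expand $0=e^n(s_1\cdots s_n)$. A term in which some $s_j$ receives no $e$ lies in $J$. The other terms add up to a power of $q$ times
$$\prod_{l=1}^n(1+q_i^2+\cdots+q_i^{2l-2})\;e(s_1)\cdots e(s_n).$$
The coefficient is nonzero, so $(J+eJ)^n\subset J$. Hence $eJ\subset J$. The same argument applies to $f_i$. By (1), $JM$ is a proper submodule preserved by $\mathcal A$, so $J=0$.

*Step 2: $\mathcal A$ is simple.* A central idempotent $\varepsilon$ is fixed by the torus, which is connected. Then $e(\varepsilon)=e(\varepsilon^2)=2\varepsilon\,e(\varepsilon)$, which forces $e(\varepsilon)=0$. Likewise $f_i\cdot\varepsilon=0$. So $\varepsilon M$ is a submodule preserved by $\mathcal A$, and $\varepsilon\in\{0,1\}$.

Thus $M=V\otimes W$ as a vector space, with $\mathcal A=\operatorname{End}(V)\otimes1$. A projective representation of a torus lifts to a linear one. So $V$ and $W$ have weight gradings that induce the grading of $M$. These give $k_i=K_i\otimes K_i'$.

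*Step 3: splitting the generators.* For $s\in\mathcal A$ we have
$$[(K_i^{-1}\otimes1)e_i,\;s]=(K_i^{-1}\otimes1)(e_i\cdot s),\qquad [f_i(1\otimes K_i'),\;s]=(f_i\cdot s)(K_i^{-1}\otimes1).$$
Both commutators lie in $\mathcal A$. Every derivation of $\mathcal A$ is inner, and its commutant is $1\otimes\operatorname{End}(W)$. Hence on $M$
$$e_i=E_i\otimes1+K_i\otimes E_i',\qquad f_i=F_i\otimes K_i'^{-1}+1\otimes F_i' .\tag{2}$$
Taking homogeneous components, we may assume that $E_i,E_i'$ have weight $\alpha_i$ and that $F_i,F_i'$ have weight $-\alpha_i$.

*Step 4: the relations.* Let $R$ be a quantum Serre element or a commutator $[e_i,f_j]$ with $i\ne j$. Using only the commutation relations with the $k$'s, one has $\Delta R=R\otimes g+g'\otimes R$ for monomials $g,g'$ in the $k$'s (see [J, Chapter 4]). The weight of $R$ is nonzero, since its pairing with $\alpha_i^\vee$ is $\pm(2-a_{ij})$. The two summands of $\Delta R$ therefore shift the grading of $V$ differently. Their sum vanishes on $V\otimes W$, so $R$ vanishes on $V$ and on $W$.

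Now fix $i$, drop it from the notation, and put $\kappa=q_i-q_i^{-1}$. The relation for $[e,f]$ on $M$ reads
$$(\kappa[E,F]+K^{-1})\otimes K'^{-1}=K\otimes(K'-\kappa[E',F']).$$
So for some scalar $\lambda$,
$$\kappa[E,F]=\lambda K-K^{-1},\qquad\kappa[E',F']=K'-\lambda K'^{-1}.$$
Suppose $\lambda=0$, and take a weight vector $v\ne0$ with $Ev=0$. Then $EF^nv$ is a nonzero multiple of $(1+q_i^2+\cdots+q_i^{2n-2})F^{n-1}v$ for all $n\geq1$. This contradicts the nilpotence of $F$.

So $\lambda=\mu^2$ with $\mu\ne0$. Replace $(K,F,K',E')$ by $(\mu K,\mu^{-1}F,\mu^{-1}K',\mu^{-1}E')$. This preserves (2) and the relations already proved, and it makes $V$ and $W$ into $U_{q_i}(\mathfrak{sl}_2)$-modules.

The eigenvalues of $K$ now lie in $\pm q_i^{\mathbb Z}$, and their ratios lie in $q_i^{\mathbb Z}$. Choose the sign of $\mu$ so that they lie in $q_i^{\mathbb Z}$. The same then holds for $K'$, and $\det K=1$ by the symmetry of $\mathfrak{sl}_2$-weights.

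After doing this for all $i$, the operator $\prod K_i^{n_i}$ is a scalar power of $q$ with determinant $1$. So it equals $1$, and so does $\prod K_i'^{\,n_i}$. Thus $V$ and $W$ are modules, and $M=V\otimes W$ by (2).

*Step 5: uniqueness.* Suppose two module structures on $V$ induce the same action on $\operatorname{End}(V)$. The two operators $K_i$ differ by a scalar power of $q$, and both have determinant $1$, so they agree. The difference of the two $E_i$ is then a multiple of $K_i$, and the difference of the two $F_i$ is a scalar. Both differences have nonzero weight, so they vanish. ∎

Let $L$ be simple and $A\mid L$. An isomorphism $L\cong A\otimes B$ is unique up to a scalar. So $\operatorname{End}(A)\otimes1$ defines a stable subalgebra $\mathcal E(A)\subset\operatorname{End}(L)$ that depends only on the isomorphism class of $A$.

**Corollary 4.** *The map $A\mapsto\mathcal E(A)$ is a bijection from isomorphism classes of divisors of $L$ to stable subalgebras of $\operatorname{End}(L)$. We have $A\mid A'$ if and only if $\mathcal E(A)\subset\mathcal E(A')$. In particular, any two divisors of $L$ have a greatest common divisor.*

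*Proof.* Bijectivity is Theorem 3. Divisibility clearly implies inclusion. Conversely, if $\mathcal E(A)\subset\mathcal E(A')\cong\operatorname{End}(A')$, apply Theorem 3 to $A'$. Greatest common divisors correspond to intersections. ∎

**Lemma 5.** *Let $A$ be prime and let $A\otimes C\otimes D$ be simple. If $A\mid C\otimes D$, then $A\mid C$ or $A\mid D$.*

*Proof.* The modules $A\otimes D$ and $C\otimes D$ divide $A\otimes C\otimes D$, so they have a greatest common divisor $G$. Both $A$ and $D$ divide $G$. Write $G=G'\otimes D$. Then $G'\mid A$ and $G'\mid C$. Either $G'\cong A$, and $A\mid C$, or $G'$ is trivial, and $A\mid D$. ∎

The rest of the proof of Theorem A removes the hypothesis that $A\otimes C\otimes D$ is simple.

## 4. Thickening along the spectral parameter

For a simple module $N$, let $N_{\mathcal O}$ be $N\otimes\mathcal O$ with the action of $N_z$. The following lemma says that the iterated self-extensions $N_{\mathcal O}/(z-1)^kN_{\mathcal O}$ are uniserial, like those of [EG, §3.5].

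**Lemma 6.** *Every nonzero finitely generated $U$-stable $\mathcal O$-submodule of $N_{\mathcal O}\otimes_{\mathcal O}\mathbb C(z)$ equals $(z-1)^kN_{\mathcal O}$ for some $k\in\mathbb Z$.*

*Proof.* Rescale the submodule so that it lies in $N_{\mathcal O}$ but not in $(z-1)N_{\mathcal O}$. It then maps onto the simple module $N$. Apply Nakayama's lemma. ∎

For any module $M$, put
$$\mathcal A_N(M)=\{s\in\operatorname{End}(M):\ c_{M,N}\,(s\otimes1)\,c_{M,N}^{-1}\text{ has entries in }\mathcal O\}.$$
This is the stabilizer of the $U$-submodule $c_{M,N}^{-1}(N_{\mathcal O}\otimes M)$. By Lemma 1(b), it is a stable subalgebra.

**Lemma 7.** *Let $V,N$ be simple and let $W\ne0$ be a module. Then $\operatorname{End}(V)\otimes1\subset\mathcal A_N(V\otimes W)$ if and only if $V\sim N$. In particular, $V\otimes W\sim N$ implies $V\sim N$ and $W\sim N$.*

*Proof.* By the hexagon identity, the inclusion is equivalent to $\mathcal A_N(V)=\operatorname{End}(V)$. This clearly holds if $V\sim N$.

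Conversely, suppose it holds, and let $r$ be a nonzero multiple of $c_{V,N}$ with rational entries. Lemmas 1(b) and 6 give
$$r^{-1}(N_{\mathcal O}\otimes V)=V\otimes(z-1)^kN_{\mathcal O}$$
for some $k$. So $(z-1)^kr$ is invertible over $\mathcal O$, and $V\sim N$.

If $V\otimes W\sim N$, the inclusion holds, so $V\sim N$. The hexagon identity then gives $W\sim N$. ∎

Combining this with Corollary 4 gives the following.

**Corollary 8.** *For simple $L,N$, let $L^N$ be the divisor of $L$ with $\mathcal E(L^N)=\mathcal A_N(L)$. A divisor $V$ of $L$ satisfies $V\sim N$ if and only if $V\mid L^N$.* ∎

In particular, by symmetry, if two simple modules satisfy $L\sim L'$, then $V\sim V'$ for all $V\mid L$ and $V'\mid L'$.

## 5. Wild primes

**Proposition 9.** *Let $B$ be a wild prime and let $M$ be any module with $M\sim B$. Then every submodule of $B\otimes M$ has the form $B\otimes M'$ for a submodule $M'\subset M$.*

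In particular, for simple $M$, the module $B\otimes M$ is simple if and only if $M\sim B$. This criterion was known when one factor is real [KKKO].

*Proof.* By Lemma 2(a), it suffices to prove the corresponding statement for $M\otimes B$.

*Endomorphisms.* Since $B$ is prime and wild, Corollary 8 gives $\mathcal A_B(B)=\mathbb C$. Let $p\in\operatorname{End}_U(M\otimes B)$. Naturality of $c_{M\otimes B,B}$ and the hexagon identity give
$$(1\otimes c_{B,B})(p\otimes1)(1\otimes c_{B,B})^{-1}=(c_{M,B}\otimes1)^{-1}(1\otimes p)(c_{M,B}\otimes1).$$
The right side has entries in $\mathcal O$. Write $p=\sum_a m_a\otimes s_a$ with the $m_a$ linearly independent. Then each $s_a$ lies in $\mathcal A_B(B)=\mathbb C$. By Lemma 1(a),
$$\operatorname{End}_U(M\otimes B)=\operatorname{End}_U(M)\otimes1.\tag{3}$$
By Lemma 2(a), this also holds with $M$ replaced by any subquotient of $M^{\oplus k}$.

*Composition factors.* Let $N$ be a composition factor of $M$. Then $N\otimes B\cong B\otimes N\cong(N\otimes B)^\vee$. Hence a simple submodule of $N\otimes B$ is also a quotient, and so is the image of an endomorphism. By (3), all endomorphisms are scalars. Thus $N\otimes B$ is simple.

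*Submodules.* It follows that a simple submodule of $M\otimes B$ is isomorphic to $N\otimes B$ for some composition factor $N$ of $M$. By (3) for $N\oplus M$, its embedding is $j\otimes1$ for a homomorphism $j:N\to M$. So each nonzero submodule of $M\otimes B$ contains some $j(N)\otimes B\neq0$. Pass to $M/j(N)$ and use induction on length. ∎

## 6. Tame modules

Let $X_1,\dots,X_r$ be simple modules with $X_i\sim X_j$ for all $i,j$, including $i=j$. Choose highest weight vectors $v_i$. Choose scalars $a_{ij}(z)$ so that $r_{ij}=a_{ij}(z)c_{X_i,X_j}$ sends $v_i\otimes v_j$ to $v_j\otimes v_i$. The top weight space is a line, so $r_{ij}$ is invertible over $\mathcal O$. The proof of Lemma 2(c) gives $r_{ji}(1)r_{ij}(1)=1$.

For $d\in\mathbb N^r$, let $\mathcal C_d$ be the full subcategory of modules isomorphic to subquotients of finite direct sums of copies of $\bigotimes_iX_i^{\otimes d_i}$. Let $\mathcal C=\bigoplus_d\mathcal C_d$ be the external direct sum. For $M\in\mathcal C_d$ and $N\in\mathcal C_{d'}$, put
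$$\sigma_{M,N}=\Big(\prod_{i,j}a_{ij}(z)^{d_id'_j}\,c_{M,N}\Big)\Big|_{z=1}.$$
By Lemma 2 and (F4), these maps are natural isomorphisms satisfying the hexagon identities. The identity $\sigma_{N,M}\sigma_{M,N}=1$ passes from the $X_i$ to tensor products and subquotients.

Thus $\mathcal C$ is a $\mathbb C$-linear abelian symmetric monoidal category. Its tensor product is exact, and a tensor product of nonzero objects is nonzero. Schur functors $\mathbb S_\lambda$ and exterior powers in $\mathcal C$ are formed using $\sigma$.

We first rule out the behaviour found in representations of supergroups.

**Lemma 10.** *For $X=X_i$, we have $\bigwedge^kX=0$ for large $k$.*

*Proof.* *Step 1: comparison with $\mathfrak{gl}(m|m)$.* By the hook length formula, the irreducible representation of $\mathfrak S_{k^2}$ of square shape $(k^k)$ has dimension at least
$$(k^2)!/(2k)^{k^2}\ge(k/6)^{k^2}.$$
For large $k$ this exceeds $\dim X^{\otimes k^2}$, so $\mathbb S_{(k^k)}X=0$. Let $m\ge1$ be maximal with $\mathbb S_{(m^m)}X\ne0$. Then $\mathbb S_\lambda X=0$ whenever $\lambda$ contains the square of side $m+1$.

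Let $H=\mathbb C^{m|m}$ and let $\mathfrak l=\mathfrak{gl}(H)=\mathfrak l_{-1}\oplus\mathfrak l_0\oplus\mathfrak l_1$. We use the following results of Sergeev [Se] and Berele–Regev [BR].

- The map $\mathbb C\mathfrak S_n\to\operatorname{End}_{\mathfrak l}(H^{\otimes n})$ is surjective. Its kernel is the sum of the blocks whose shape contains the square of side $m+1$.
- The $\mathfrak l$-module $Y=\mathbb S_{(m^m)}H$ is irreducible, with character $\prod_{a,b=1}^m(x_a+y_b)$.

By the first, there is a linear symmetric monoidal functor $\Phi$ from direct summands of tensor powers of $H$ to $\mathcal C$, with $\Phi(H)=X$.

By the second, $\dim Y=2^{m^2}$, and the components of $Y$ of highest and lowest degree in the $x_a$ are one-dimensional. Call these $\mathfrak l_0$-modules $\chi_\pm$, where $\mathfrak l_{\pm1}$ kills $\chi_\pm$. Comparing dimensions gives $Y\cong\operatorname{Ind}_{\mathfrak l_0+\mathfrak l_{\pm1}}^{\mathfrak l}\chi_\pm$ for both signs. By the PBW theorem, the restriction of $Y$ to $\mathfrak l_0+\mathfrak l_1$ is $\operatorname{Ind}_{\mathfrak l_0}^{\mathfrak l_0+\mathfrak l_1}\chi_-$. The tensor identity now gives
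$$Y\otimes Y\otimes H^{\otimes n}\cong\operatorname{Ind}_{\mathfrak l_0}^{\mathfrak l}(\chi_+\otimes\chi_-\otimes H^{\otimes n}),$$
compatibly with permuting and adding factors $H$.

The projection of the $j$-th factor $H$ onto its even part is $\mathfrak l_0$-linear, so it induces an idempotent endomorphism of this $\mathfrak l$-module. Apply $\Phi$. We obtain a nonzero object $Q=\Phi(Y\otimes Y)$ and an idempotent $p\in\operatorname{End}_U(Q\otimes X)$ with the following properties. Let $p_j\in\operatorname{End}_U(Q\otimes X^{\otimes n})$ be the conjugate of $p\otimes1$ by the transposition $(1\,j)$ of the factors $X$. Then
$$p_1p_2=p_2p_1,\qquad\mathsf a\,p_1\cdots p_{m+1}=0,\qquad\mathsf s\,(1-p_1)\cdots(1-p_{m+1})=0.\tag{4}$$
Here $\mathsf a$ and $\mathsf s$ are the antisymmetrizer and symmetrizer on $X^{\otimes(m+1)}$. The last two identities hold because the even and odd parts of $H$ have dimension $m$.

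*Step 2: $p$ becomes a scalar on a submodule.* Replace $Q$ by a minimal nonzero submodule $Q'$ such that $p$ preserves $Q'\otimes X$. The identities (4) persist. Put
$$p'=\sigma_{Q,X}\,p\,\sigma_{Q,X}^{-1}\in\operatorname{End}_U(X\otimes Q).$$
Conjugation by $\sigma_{Q,X}\otimes1$ sends $p_1$ to $p'\otimes1$ and, by naturality, sends $p_2$ to $1\otimes p$. So $p'\otimes1$ and $1\otimes p$ commute on $X\otimes Q\otimes X$.

Regard $p'$ as a matrix with entries in $\operatorname{End}(Q)$, and let $\mathcal A$ be the unital algebra generated by these entries. Their span is the image of the module map $X^*\otimes X\to\operatorname{End}(Q)$ adjoint to $(\mathrm{ev}\otimes1)(1\otimes p')$. So $\mathcal A$ is stable. The commutation just proved says that $p$ commutes with $\mathcal A\otimes1$.

If $\mathcal A$ preserves a submodule $Q'$, then $p'$ preserves $X\otimes Q'$, so $p$ preserves $Q'\otimes X$. By minimality, Theorem 3 applies. We get $Q=V\otimes W$ with
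$$p'\in\operatorname{End}(X\otimes V)\otimes1_W,\qquad p\in1_V\otimes\operatorname{End}(W\otimes X).$$
Since $p$ preserves $V'\otimes W\otimes X$ for every submodule $V'\subset V$, minimality also shows that $V$ is simple.

By Lemma 7, $V\sim X$ and $W\sim X$. So $\sigma_{Q,X}=(\alpha\otimes1)(1\otimes\beta)$ for module isomorphisms $\alpha:V\otimes X\to X\otimes V$ and $\beta:W\otimes X\to X\otimes W$. On $V\otimes X\otimes W$ we have
$$(1\otimes\beta)\,p\,(1\otimes\beta)^{-1}=(\alpha\otimes1)^{-1}\,p'\,(\alpha\otimes1).$$
The left side commutes with $\operatorname{End}(V)$, and the right side commutes with $\operatorname{End}(W)$. Hence both equal $1\otimes p_0\otimes1$. By Lemma 1(a), $p_0$ is a $U$-linear idempotent of the simple module $X$. Thus $p=0$ or $p=1$.

If $p=0$, then (4) gives $\mathsf s=0$. This is impossible, since $\mathsf s$ fixes $v_i^{\otimes(m+1)}$. So $p=1$, and (4) gives $\bigwedge^{m+1}X=0$. ∎

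**Proposition 11.** *There are a connected reductive group $G$ and a fully faithful exact monoidal functor $\omega:\mathcal C\to\operatorname{Rep}G$ which identifies the subobjects of each $M$ with the subrepresentations of $\omega(M)$.*

*Proof.* *Determinants.* Let $\operatorname{rk}M$ be the supremum of the $k$ with $\bigwedge^kM\ne0$. If $k=\operatorname{rk}M$ is finite, put $\det M=\bigwedge^kM$. In that case Schur–Weyl duality gives a symmetric monoidal functor $\Phi_M$ from polynomial representations of $GL_k$ to $\mathcal C$, sending $\mathbb C^k$ to $M$. In particular $\sigma_{\det M,\det M}=1$.

We use two standard formulas (see [D2, §1]). For an exact sequence $0\to M'\to M\to M''\to0$, the object $\bigwedge^kM$ is filtered by the objects $\bigwedge^jM'\otimes\bigwedge^{k-j}M''$. Also $\bigwedge^k(M\otimes N)=\bigoplus_{\lambda\vdash k}\mathbb S_\lambda M\otimes\mathbb S_{\lambda^t}N$. By these formulas and Lemma 10, every object has finite rank. Since tensor products of nonzero objects are nonzero,
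$$\det M\cong\det M'\otimes\det M'',\qquad\det(M\otimes N)\cong(\det M)^{\otimes\operatorname{rk}N}\otimes(\det N)^{\otimes\operatorname{rk}M}.$$
So every $\det M$ is a tensor factor of a power of $D=\det(X_1\oplus\cdots\oplus X_r)$.

*Inverting $D$.* We argue as in [KKKO]. Let $Y\subset D\otimes M$ be a subobject. Since $\sigma_{D,D}=1$, we have $\sigma_{D,D\otimes M}=1\otimes\sigma_{D,M}$. Naturality gives
$$Y\otimes D=D\otimes\sigma_{D,M}(Y)\quad\text{inside }D\otimes M\otimes D .$$
Thus $Y$ is preserved by $\operatorname{End}(D)\otimes1$, and $Y=D\otimes M'$ by Lemma 1(b). Applying this to graphs of morphisms shows that $D\otimes-$ is also fully faithful.

Let $\mathcal T$ be the direct limit of the sequence $\mathcal C\to\mathcal C\to\cdots$ in which each arrow is $D\otimes-$. Its objects are the symbols $M\otimes D^{-n}$. It is abelian, and it contains $\mathcal C$ as a full subcategory closed under subquotients. Since $\sigma_{D,D}=1$, the symmetric monoidal structure extends to $\mathcal T$, and $D$ becomes invertible. This is the same construction as the inversion of the Lefschetz motive. Every $\det M$ is then invertible.

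*Rigidity.* Let $k=\operatorname{rk}M\ge1$, $E=\mathbb C^k$ and $E'=\bigwedge^{k-1}E\cong E^*\otimes\det$. Evaluation and coevaluation, twisted by $\det$, are maps $E'\otimes E\to\det$ and $\det\to E\otimes E'$ of polynomial representations. They satisfy the duality identities twisted by $\det$. Applying $\Phi_M$ shows that $\bigwedge^{k-1}M\otimes(\det M)^{-1}$ is dual to $M$. Hence $\mathcal T$ is rigid.

*The group.* We apply Deligne's theorem [D1, 7.1 and 6.20]. It says that a rigid $\mathbb C$-linear abelian symmetric monoidal category with $\operatorname{End}(1)=\mathbb C$ and a tensor generator, in which each object has a vanishing exterior power, is equivalent to $\operatorname{Rep}G$ for a linear algebraic group $G$. Our generator $\bigoplus X_i$ is semisimple. So $G$ has a faithful semisimple representation and is reductive.

Finally, $K_0(\mathcal C)$ embeds in $K_0(U)[t_1,\dots,t_r]$. Its localization $K_0(\mathcal T)$ at $[D]$ is therefore a domain. If $\rho$ is the regular representation of $G/G^\circ$, then $[\rho]([\rho]-\dim\rho)=0$. So $[\rho]=\dim\rho$, and $G$ is connected. ∎

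**Corollary 12.** *Let $L$ be a tame simple module.*

(a) *If $L\cong B\otimes A$, then every submodule of $B\otimes A\otimes A$ has the form $B\otimes N$.*

(b) *If $Y_1,\dots,Y_n$ divide $L$ and $Y_i\otimes Y_j$ is simple for all $i\neq j$, then $Y_1\otimes\cdots\otimes Y_n$ is simple.*

Part (b) is a special case of a theorem of Hernandez [H].

*Proof.* By the remark after Corollary 8, we may take the divisors in question as the $X_i$. It then suffices to prove the statements for $G$.

Suppose a simple ideal $\mathfrak s\subset\operatorname{Lie}G$ acts nontrivially on two irreducible representations $V,V'$. The self-dual representation $\mathfrak s$ occurs in both $\operatorname{End}V$ and $\operatorname{End}V'$. Hence $\dim\operatorname{End}_G(V\otimes V')\ge2$, and $V\otimes V'$ is reducible.

So in (b) the sets of simple ideals acting nontrivially on the $\omega(Y_i)$ are disjoint, and the tensor product is irreducible. In (a), a sum of simple ideals acts irreducibly on $\omega(B)$ and trivially on $\omega(A)$. This gives the assertion. ∎

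## 7. Proof of Theorem A

**Step 1: separating tame and wild factors.** Take any prime factorization of a simple module $L$. Write $L=T\otimes W$, where $T$ is the product of the tame factors and $W=B_1\otimes\cdots\otimes B_k$ is the product of the wild ones. We claim that $T\cong L^L$, in the notation of Corollary 8.

By Lemma 2(b) and (d), $T\sim L$. So $L^L=T\otimes V$ for some $V\mid W$. Suppose $V$ has a prime divisor $P$. Then $P\sim L$, so $P\sim B_j$ for all $j$. Also $B_l\sim B_j$ for $l\ne j$. Applying Proposition 9 successively to $B_k,\dots,B_1$ shows that $W\otimes P$ is simple.

Since $P\mid W$, repeated use of Lemma 5 gives $P\cong B_j$ for some $j$. Then $B_j\sim B_j$, a contradiction. So $V$ is trivial, which proves the claim.

Thus $T$ and $W$ are independent of the factorization, and $T$ is tame. It suffices to prove the theorem in two cases: $L$ is tame, or all the $A_i$ are wild.

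**Step 2: matching one factor.** Put $A=A_r$ and $B=A_1\otimes\cdots\otimes A_{r-1}$. In both cases,
$$\text{every submodule of }L\otimes A=B\otimes A\otimes A\text{ is preserved by }\mathcal E(B)\otimes1.\tag{5}$$
In the tame case this is Corollary 12(a). In the wild case, apply Proposition 9 successively to $A_1,\dots,A_{r-1}$. This is allowed because $A_{i+1}\otimes\cdots\otimes A_r\otimes A_r\sim A_i$ for $i<r$.

Suppose that no $C_j$ is isomorphic to $A$. Fix $j$ and write $L=D_j\otimes C_j$. Since $A$ and $C_j$ are non-isomorphic primes, $B$ and $D_j$ are distinct maximal proper divisors of $L$. By Corollary 4, the algebras $\mathcal E(B)$ and $\mathcal E(D_j)$ together generate $\operatorname{End}(L)$.

Let $N\subset C_j\otimes A$ be a submodule. The submodule $D_j\otimes N\subset L\otimes A$ is preserved by $\mathcal E(D_j)\otimes1$. By (5), it is also preserved by $\mathcal E(B)\otimes1$. By Lemma 1(b), it equals $L\otimes A'$ for a submodule $A'$ of the simple module $A$. So $N$ is zero or all of $C_j\otimes A$. Thus $C_j\otimes A$ is simple for every $j$.

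In the wild case we get $C_j\sim A$ for all $j$. Hence $L\sim A$, and $A\sim A$ by Lemma 7. This is a contradiction.

In the tame case, Corollary 12(b) shows that $A\otimes C_1\otimes\cdots\otimes C_s$ is simple. Lemma 5 then gives $A\mid C_j$ for some $j$, again a contradiction.

So $A\cong C_j$ for some $j$. Cancel this factor and use induction on $r$. ∎

## 8. Proofs of the corollaries

**Corollary B.** An irreducible representation is uniquely a product of irreducibles, each supported in a single inertial class of cuspidal representations, with these classes distinct. All such products are irreducible [Z]. We may therefore work in one inertial class. The equivalences of Bushnell and Kutzko [BK] are compatible with induction. They reduce the statement to simple modules over the affine Hecke algebras $\mathcal H_k$ of $GL_k$, $k\le n$, with a parameter that is not a root of unity.

Fix $N>n$. Chari and Pressley [CP3] identify finite-dimensional $\mathcal H_k$-modules with those $U_q(L\mathfrak{sl}_N)$-modules whose $U_q(\mathfrak{sl}_N)$-constituents occur in $(\mathbb C^N)^{\otimes k}$. Their equivalences turn induction into tensor product. A simple module of highest weight $\sum\lambda_i\omega_i$ lies in the $k$-th category exactly when $\sum i\lambda_i=k$. This quantity is additive in the highest weight. So every tensor factorization comes from a factorization under induction, and Theorem A applies. ∎

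**Corollary C.** Let $\mathcal X$ be the variety of module structures on the weight-graded vector space $L=V(\pi)$. A small deformation means a point of $\mathcal X$ near $L$ in the classical topology.

Such a point is a simple module $V(\pi')$ with $\pi'$ near $\pi$. Write each root of $\pi'$ as $a\zeta$, where $a$ is the corresponding root of $\pi$ and $\zeta$ is near $1$. Grouping the roots by the value of $\zeta$ gives a factorization $\pi=\prod_k\pi^{(k)}$. A ratio $a\zeta/(b\zeta')$ with $\zeta\ne\zeta'$ is close to $a/b$ but different from it, so it avoids $\Sigma$. By (F2),
$$V(\pi')\cong\bigotimes_kV(\pi^{(k)})_{z_k}$$
for suitable $z_k$. Comparing dimensions and using (F1) gives $L\cong\bigotimes_kV(\pi^{(k)})$. By Theorem A, these factors arise by partitioning the $P_i$. This proves the first assertion.

Let $\Gamma$ be the group of graded linear automorphisms of $L$. Shifting the $P_i$ and conjugating gives a morphism $(\Gamma/\mathbb C^\times)\times(\mathbb C^\times)^r\to\mathcal X$. Its fibres over simple modules are finite, by Schur's lemma and (F1). So the tangent space of $\mathcal X$ at $L$ has dimension at least $\dim\Gamma-1+r$. Tangent vectors give self-extensions of $L$. The split ones form the image of $\operatorname{Lie}\Gamma$, which has dimension $\dim\Gamma-1$. Hence $\dim\operatorname{Ext}^1(L,L)\ge r$. ∎

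## References

[BC] M. Brito, V. Chari, *Alternating snake modules and a determinantal formula*, arXiv:2412.03750.

[BCM] M. Brito, V. Chari, A. Moura, *Demazure modules of level two and prime representations of quantum affine $\mathfrak{sl}_{n+1}$*, arXiv:1504.00178.

[Bi] Y. Bi, *Prime factor multiplicities in determinantial modules*, arXiv:2612.00867.

[BK] C. Bushnell, P. Kutzko, *The admissible dual of $GL(N)$ via compact open subgroups*, Princeton, 1993; *Semisimple types in $GL_n$*, Compositio Math. 119 (1999).

[BR] A. Berele, A. Regev, *Hook Young diagrams with applications to combinatorics and to representations of Lie superalgebras*, Adv. Math. 64 (1987).

[C] V. Chari, *Braid group actions and tensor products*, Int. Math. Res. Not. 2002.

[CMY] V. Chari, A. Moura, C. Young, *Prime representations from a homological perspective*, arXiv:1112.6376.

[CP1] V. Chari, A. Pressley, *Quantum affine algebras*, Comm. Math. Phys. 142 (1991).

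[CP2] V. Chari, A. Pressley, *A guide to quantum groups*, Cambridge, 1994.

[CP3] V. Chari, A. Pressley, *Quantum affine algebras and affine Hecke algebras*, Pacific J. Math. 174 (1996).

[CP4] V. Chari, A. Pressley, *Minimal affinizations of representations of quantum groups: the simply laced case*, J. Algebra 184 (1996).

[D1] P. Deligne, *Catégories tannakiennes*, The Grothendieck Festschrift II, Birkhäuser, 1990.

[D2] P. Deligne, *Catégories tensorielles*, Moscow Math. J. 2 (2002).

[EFK] P. Etingof, I. Frenkel, A. Kirillov Jr., *Lectures on representation theory and Knizhnik–Zamolodchikov equations*, AMS, 1998.

[EG] K. Erdmann, R. M. Green, *On representations of affine Temperley–Lieb algebras, II*, Pacific J. Math. 191 (1999).

[FR] E. Frenkel, N. Reshetikhin, *The $q$-characters of representations of quantum affine algebras and deformations of $W$-algebras*, Contemp. Math. 248 (1999).

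[GL] K. Goodearl, E. Letzter, *Prime ideals in skew and $q$-skew polynomial rings*, Mem. Amer. Math. Soc. 109 (1994).

[GLS] C. Geiss, B. Leclerc, J. Schröer, *Factorial cluster algebras*, Doc. Math. 18 (2013).

[H] D. Hernandez, *Simple tensor products*, Invent. Math. 181 (2010).

[HL] D. Hernandez, B. Leclerc, *Cluster algebras and quantum affine algebras*, Duke Math. J. 154 (2010).

[J] J. C. Jantzen, *Lectures on quantum groups*, AMS, 1996.

[K] M. Kashiwara, *On level-zero representations of quantized affine algebras*, Duke Math. J. 112 (2002).

[KKKO] S.-J. Kang, M. Kashiwara, M. Kim, S.-j. Oh, *Simplicity of heads and socles of tensor products*, Compositio Math. 151 (2015).

[KKOP] M. Kashiwara, M. Kim, S.-j. Oh, E. Park, *Monoidal categorification and quantum affine algebras*, Compositio Math. 156 (2020); *II*, Invent. Math. 236 (2024).

[L] B. Leclerc, *Imaginary vectors in the dual canonical basis of $U_q(\mathfrak n)$*, Transform. Groups 8 (2003).

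[Sa] D. S. Sage, *Group actions on central simple algebras*, arXiv:math/9901130.

[Se] A. N. Sergeev, *The tensor algebra of the identity representation as a module over the Lie superalgebras $\mathfrak{gl}(n,m)$ and $Q(n)$*, Math. USSR Sbornik 51 (1985).

[Z] A. Zelevinsky, *Induced representations of reductive $p$-adic groups II*, Ann. Sci. École Norm. Sup. 13 (1980).
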